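\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf e}
\newcommand{\HH}{\mathbf H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}

\title[Soliton models for singularities of the mean curvature flow]{Soliton models for singularities of the mean curvature flow in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every singular point of the mean curvature flow of a closed immersed submanifold of $\R^N$ has a nonflat soliton among its blow-up limits. The soliton is a complete self-shrinker, a complete translator, a complete minimal submanifold, or the product of a Euclidean space with a minimal cone over a smooth closed link. The dimension and codimension are arbitrary, and nothing is assumed about convexity, embeddedness, topology or multiplicity. The main point is that a singularity whose iterated tangent flows are all unions of planes must conceal a translator or a minimal submanifold.
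\end{abstract}

\maketitle

\section{Introduction}

Let $F:M^n\times[0,T)\to\R^N$ be a family of immersions of a closed manifold which solves
\[
\partial_tF=\HH ,
\]
where $\HH$ is the mean curvature vector and $T<\infty$ is maximal. We call $(x_0,T)$ a \emph{singular point} if the second fundamental form $A$ is unbounded in each of its neighbourhoods. One expects the flow near such a point to resemble a \emph{soliton}, that is, a solution of one of the equations
\[
\HH=-\tfrac12x^\perp,\qquad \HH=\ee^\perp,\qquad \HH=0,
\]
where $\ee$ is a unit vector. These are the self-shrinkers, the translators and the minimal submanifolds.

Huisken's monotonicity formula \cite{Hu} confirms this for singularities of Type I. At any singular point it gives a tangent flow which is a self-shrinker in a weak sense \cite{I2,W1}. However, this tangent flow can be a union of planes, possibly with multiplicity, and then it does not describe the region of large curvature. This already happens when a loop of a plane curve contracts to a cusp.

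Translators enter at this point. Angenent \cite{An} and Altschuler \cite{Al} found the grim reaper at Type II singularities of curves. For mean convex hypersurfaces, Huisken and Sinestrari \cite{HS} obtained convex translators from their convexity estimates and Hamilton's Harnack inequality \cite{Ha}; see also White \cite{W2}. These results are the main motivation for classifying translators. Gama and Mart\'in \cite{GM} classified those asymptotic to two half-hyperplanes outside a non-vertical cylinder, and recent work on surfaces can be found in \cite{GMM,Pe}. Without convexity, though, there is no Harnack inequality to turn an eternal solution into a translator.

Other known results need special structure. For embedded surfaces in $\R^3$, Bamler and Kleiner \cite{BK} proved multiplicity one, so that tangent flows at singular points are never flat. For immersed surfaces, Ilmanen \cite{I2} showed that tangent flows have smooth support, and the curvature lost in the limit is carried by minimal bubbles \cite{Bub}. These arguments use the Gauss--Bonnet formula. In higher dimensions, Han and Wang \cite{HW} obtain smooth support for embedded hypersurfaces with $\int|A|^n$ bounded. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} showed that certain ancient Lagrangian flows asymptotic to two planes are translators.

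Here we find a nonflat soliton with no hypothesis on the flow. \emph{Nonflat} means $A\not\equiv0$, and limits are understood in the pointed smooth sense of Section \ref{back}.

\begin{Theorem}\label{main}
Let $(x_0,T)$ be a singular point of the mean curvature flow of a closed immersed submanifold $M^n$ of $\R^N$. Then some blow-up limit at $(x_0,T)$ is the flow of one of the following nonflat solitons:
\begin{enumerate}[(a)]
\item a complete self-shrinker;
\item a complete translator;
\item a complete minimal submanifold;
\item a product $(C\setminus\{0\})\times\R^k$, where $0\le k\le n-3$ and $C$ is the cone over a smooth closed immersed minimal submanifold of a sphere.
\end{enumerate}
\end{Theorem}

It is a consequence of the corresponding statement for ancient solutions.

\begin{Theorem}\label{ancient}
Every nonflat, complete, ancient mean curvature flow in $\R^N$ with bounded curvature and finite entropy has a limit of one of the types {\rm(a)--(d)}.
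\end{Theorem}

Theorem \ref{ancient} also applies to singularities in a compact Riemannian manifold, since their blow-up limits are Euclidean and have finite entropy. In many situations some of the alternatives disappear.

\begin{Corollary}\label{cor}
In Theorem \ref{main}:
\begin{enumerate}[i.]
\item if $n\le2$, the soliton is smooth and complete;
\item if $|A|\le C(1+|\HH|)$ along the flow, it is a complete self-shrinker or a complete translator;
\item if the flow is Lagrangian of zero Maslov class, it is a translator or it is minimal.
\end{enumerate}
\end{Corollary}

The last item agrees with the picture proposed by Joyce \cite{Jo}. All four types occur as limits: (a) for the round sphere, (b) for the cusp, and (c) and (d) for the solutions of Vel\'azquez \cite{Ve}. We point out two limitations. We do not prove that a limit of type (d) is always accompanied by a complete one. Also, we do not claim that the soliton is found at the points of maximal curvature.

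This paper is organized as follows. In Section \ref{back} we choose an ancient flow of least entropy and observe that, if Theorem \ref{ancient} failed, all its weak soliton limits would be flat. In Section \ref{gauss} we show that the Gauss map of this flow is controlled pointwise by the heat potential of $|\HH|^2$. In Section \ref{reg} we deduce that weak convergence to static planes is smooth, whatever the multiplicities. In Section \ref{proofs} we locate a front of high curvature which advances into flat sheets, and we show that it produces a nonflat translator.

Some ideas come from elsewhere. The barriers of Section \ref{gauss} rest on the observation of Stein and Weiss \cite{SW} that certain powers $p<1$ of the length of a harmonic gradient are subharmonic. Regularity in the absence of bubbles is a theme of Lin and Wang \cite{LW} for harmonic maps. Gallay and Risler \cite{GR} used energies with moving exponential weights to produce travelling waves.

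\section{Background}\label{back}

\subsection{Flows and their limits}
The symbol $\partial_t$ denotes the derivative at a fixed point of $M$, and the curves $t\mapsto F(p,t)$ are called \emph{trajectories}. We write $\mu_t$ for the area measure, $\iint$ for integration against $d\mu_t\,dt$, and $Q_r(X)=B_r(x)\times(t-r^2,t+r^2)$ for $X=(x,t)$. The centre is omitted when it is the origin. Functions on $\R^N\times\R$ are also regarded as functions on the flow.

A \emph{rescaling} is the image of a flow under a rigid motion, a time translation and a parabolic dilation. A flow $F'$ of a connected manifold $M'$ is a \emph{limit} of $F$ if there are rescalings $F_i$, and open embeddings $\phi_i$ of an exhaustion of $M'$ into $M$, such that $F_i\circ\phi_i\to F'$ smoothly on compact sets. It is a \emph{blow-up limit at $(x_0,T)$} if the centres of the rescalings tend to $(x_0,T)$ and the dilation factors tend to infinity. By a diagonal argument, a limit of a limit is a limit, and a limit of a blow-up limit is a blow-up limit.

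We use two standard facts \cite{Ec}. Flows with locally bounded curvature and area in an open set subconverge smoothly there to a properly immersed flow. Near a point where the curvature of a sequence is unbounded, point selection gives a complete ancient limit with $|A|\le1$ and with equality at the origin at time $0$.

Put
\[
\Box=\partial_t-\Delta,\qquad \Box^*=\partial_t+\Delta-|\HH|^2,
\]
so that $\iint\chi\,\Box f=-\iint f\,\Box^*\chi$ for compactly supported $\chi$. A \emph{subsolution} satisfies $\Box f\le0$ weakly. Let $G$ be the Grassmannian of $n$-planes and let $P$ be the Gauss map, so that $|\nabla P|=|A|$.

\begin{Theorem}[Wang \cite{Wa}]
The Gauss map solves the harmonic map heat flow for the induced metrics. Thus, for every smooth function $\psi$ on $G$,
\begin{equation}\label{wang}
\Box\,\psi(P)=-\sum_{j=1}^n\operatorname{Hess}\psi(\nabla_jP,\nabla_jP).
\end{equation}
\end{Theorem}

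\subsection{Monotonicity and heat potentials}
For $X=(x,t)$ and $\tau>0$ let
\[
\rho_X(y,t-\tau)=(4\pi\tau)^{-n/2}e^{-|x-y|^2/4\tau},\qquad v_X=\frac{x-y}{2\tau},
\]
and let $\rho_X=0$ at times $\ge t$. Huisken's formula \cite{Hu,Ec} says that $\Box^*\rho_X=-|\HH-v_X^\perp|^2\rho_X$. Equivalently,
\begin{equation}\label{huisken}
\frac{d}{dt}\int f\rho_X\,d\mu_t=\int\big(\Box f-f\,|\HH-v_X^\perp|^2\big)\rho_X\,d\mu_t .
\end{equation}
In particular, a bounded subsolution $f\ge0$ satisfies $f(X)\le\int f\rho_X\,d\mu_{t-\tau}$ at each point $X$ of the flow.

The \emph{entropy} $\lambda$ is the supremum of $\Theta(X,\tau)=\int\rho_X\,d\mu_{t-\tau}$. For an ancient flow, $\Theta(X,\tau)$ increases to $\lambda$ as $\tau\to\infty$, for every $X$. Finite entropy implies $\mu_t(B_r)\le Cr^n$ and $\iint_{Q_r}|\HH|^2\le Cr^n$ at all centres. Hence Gaussian tails are uniformly small, and we shall not mention them when passing to limits.

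The \emph{potential} of a region $E$ of space-time is $u(X)=\iint_E\rho_X|\HH|^2$. We write $u(X,s)$ for the potential at $X=(x,t)$ of $\R^N\times(t-s,t)$.

\begin{Lemma}\label{potential}
Consider a complete flow with bounded curvature and entropy at most $\lambda$.
\begin{enumerate}[(a)]
\item If $u$ is the potential of a region $E$ bounded below in time, then $\Box u\ge0$, and $\Box u\ge|\HH|^2$ in the interior of $E$.
\item For $X=(x,t)$ and $s>0$,
\[
\int\rho_X\,u\,d\mu_{t-s}\le\lambda\iint_{E\cap\{\text{\rm times}\,<\,t-s\}}\rho_X|\HH|^2 .
\]
\item If $E=Q_2$, $\mathcal E=\iint_E|\HH|^2$ and $q=1+1/n$, then $\int u\,d\mu_t\le\lambda\mathcal E$ and $\iint_{Q_2}u^q\le C\mathcal E^q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For fixed $Y=(y,t-\tau)$, the function $X\mapsto\rho_X(Y)$ satisfies
\[
\Box\rho_X(Y)=\frac{|(x-y)^\perp|^2}{4\tau^2}\,\rho_X(Y)\ge0 .
\]
Let $u^\epsilon$ be obtained by integrating only over $\tau>\epsilon$. Then $\Box u^\epsilon\ge\int_E\rho_X|\HH|^2d\mu_{t-\epsilon}$. In the interior of $E$ the right side is at least $|\HH|^2-o(1)$, locally uniformly. Since $u^\epsilon\to u$ uniformly, (a) follows.

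As a function of $Z$, the product $\rho_X(Z)\rho_Z(Y)$ is $\rho_X(Y)$ times a normalized Gaussian. This gives (b). Item (c) follows from Minkowski's inequality and $\int\rho_X(Y)^q\,d\mu_t(X)\le C\tau^{-1/2}$.
\end{proof}

Computations with the chain rule for $u$ are to be carried out with $u^\epsilon$, letting $\epsilon\to0$ for each fixed flow.

\subsection{Compactness and a flow of least entropy}

\begin{Theorem}[Compactness \cite{Br,I1}]
A sequence of flows with bounded entropy has a subsequence which converges to an integral Brakke flow. The measures $\mu_t^i$ converge for every $t$, and the varifolds converge after integration in time.
\end{Theorem}

We call this a \emph{weak limit}. It is \emph{static} on an open interval $I$ if it equals a fixed stationary varifold $V$ there. The identity $\iint\chi|\HH|^2=\iint\partial_t\chi$ and the first variation formula show that this happens if and only if $\iint|\HH|^2\to0$ on compact subsets of $\R^N\times I$. In that case $\mu_t^i\to V$ locally uniformly in $t\in I$.

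\emph{From now on we assume that Theorem \ref{ancient} fails for some flow.} Consider its complete ancient limits on $(-\infty,0]$ which satisfy $|A|\le1$, with equality at the origin at time $0$. They form a nonempty compact class, on which the entropy is lower semicontinuous. We fix a member $\cM$ of least entropy $\lambda$. It has no limit of the types (a)--(d). All sequences $\cM_i$ below consist of rescalings of $\cM$, and we pass to subsequences freely.

We call a varifold \emph{flat} if it is a finite sum of affine $n$-planes, or a finite sum of half-planes with a common edge. Its \emph{directions} are the corresponding points of $G$. If it has entropy at most $\lambda$, there are at most $m:=\lceil2\lambda\rceil$ of them.

\begin{Lemma}\label{flat}
Suppose that, on an open interval $I$, a weak limit of $\cM_i$ is the flow of a varifold self-shrinker, translator or stationary varifold. Then it is static on $I$ and flat.
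\end{Lemma}

\begin{proof}
If the curvature of $\cM_i$ is locally bounded in $\R^N\times I$, the limit is a smooth properly immersed soliton. Each of its components is a limit of $\cM$, hence a plane.

Otherwise the curvature is unbounded near some $X=(x,t_0)$ with $t_0\in I$. Point selection gives an ancient limit of entropy at least $\lambda$, at scales tending to zero and at points tending to $X$. By monotonicity, the weak limit has $\Theta(X,\tau)=\lambda$ for all $\tau>0$. It is therefore self-similar about $X$ before time $t_0$ \cite{W1}.

It follows that $V=\mu_{t_0}$ is a cone with vertex $x$, whose mean curvature is homogeneous of degree $-1$. The soliton equation says that this mean curvature is the normal part of a constant vector, which has degree $0$. So it vanishes, and the limit is static on $I$.

The points where $V$ has density $\lambda$ form an affine subspace $S$, along which $V$ is invariant. By the preceding argument, the convergence is smooth away from $S$. Thus $V$ is a multiple of $S$, or it is the product of $S$ and a cone over a smooth closed immersed minimal link. A nonflat component would be a limit of type (d). Hence the link consists of points or of great spheres, possibly multiply covered, and $V$ is flat.
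\end{proof}

\section{The Gauss Map Lemma}\label{gauss}

Weak convergence to planes allows the Gauss map to turn slowly, through a large angle, over many scales. In this section we exclude this wherever the potential of $|\HH|^2$ is small. We first need barriers on $G$ that grow sublinearly. Put $p=1-\frac1{4n}$.

\begin{Lemma}\label{barrier}
There is $C_1=C_1(n,N,m)$ with the following property. For each $J\ge2$ there are $\delta_0,C_2>0$ such that, if $\delta\le\delta_0$ and $\cP\subset G$ has at most $m$ points, then the $J\delta$-neighbourhood of $\cP$ carries a Lipschitz function $\psi$ satisfying:
\begin{enumerate}[i.]
\item $0\le\psi\le C_1J^p$;
\item $\psi=0$ near $\cP$, and $\psi\ge1$ where $\dist(\cdot,\cP)\ge\delta$;
\item $\Box\,\psi(P)\le C_2\delta^{-2}|\HH|^2$ weakly, along any flow.
\end{enumerate}
\end{Lemma}

\begin{proof}
Splitting off the trace of $A$ gives $|A(e,\cdot)|\le\sqrt{1-1/n}\,|A|+|\HH|/n$ for unit vectors $e$. So if $|\HH|\le c_n|A|$ and $A\neq 0$, the tensor $|A|^{-2}\sum_j\nabla_jP\otimes\nabla_jP$ belongs to
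\[
\mathcal K=\{\Sigma\ge0:\ \operatorname{tr}\Sigma=1,\ \text{all eigenvalues of $\Sigma$ are}\le1-\tfrac1{2n}\}.
\]

We work first in $\R^d$, where $d=\dim G$. A \emph{piece} is a function $a|z-b|^p+(\text{affine})$ with $a>0$. Since $(2-p)(1-\frac1{2n})<1$, a piece $f$ satisfies $\langle D^2f,\Sigma\rangle>0$ for all $\Sigma\in\mathcal K$ and $z\ne b$. A continuous function on $\R^d$ is \emph{admissible for $\cP$} if, near each point outside $\cP$, it is the maximum of finitely many pieces which are smooth there.

\emph{Step 1. For finite $\cP$ there is an admissible $h\ge0$ which vanishes exactly on $\cP$ and is comparable to $|z|^p$ at infinity.}

For one point $b$, take $|z-b|^p$. In general, choose a linear function $\ell$ with a strict maximum over $\cP$ at $b$, and let $h'$ be the function for $\cP\setminus\{b\}$. For small $\epsilon$, the piece $g=\ell(z-b)+\epsilon|z-b|^p$ is negative on $\cP\setminus\{b\}$. As $p<1$, it is positive on a punctured closed ball $\overline B_r(b)\setminus\{b\}$.

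Choose $K$ with $Kg>h'$ on $\partial B_r(b)$. Put $h=Kg$ in this ball and $h=\max(h',Kg)$ outside. To correct the growth, take $R$ with $\cP\subset B_R$, and $K'$ with $K'(|z|^p-R^p)>h$ on $\partial B_{2R}$. Use the maximum of these two functions in $B_{2R}$, and the former outside.

\emph{Step 2. There is $C_m$ such that each $\cP$ with at most $m$ points has an admissible $\psi_0$ with $\dist(\cdot,\cP)^p\le\psi_0\le C_m\dist(\cdot,\cP)^p$.}

We use induction on $m$, the case $m=1$ being clear. The statement is invariant under similarities. So it suffices to obtain a uniform constant along a convergent sequence $\cP_i\to\cP_\infty$ of sets of diameter one.

The part of $\cP_i$ near a point $b_j\in\cP_\infty$ has fewer than $m$ points. Let $\psi_{ij}$ be its function, and let $r$ be a quarter of the least distance in $\cP_\infty$. Subtracting a small constant from the function of Step 1 for $\cP_\infty$, we get $h_0$ which is negative near $\cP_\infty$ and positive outside the open balls $B_r(b_j)$.

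Choose $K$, independent of $i$, such that $Kh_0>\psi_{ij}$ on $\partial B_r(b_j)$ and $Kh_0\ge\dist(\cdot,\cP_i)^p$ outside the balls. The function equal to $\max(\psi_{ij},Kh_0)$ in $B_r(b_j)$ and to $Kh_0$ elsewhere has the required bounds.

\emph{Step 3.} Each component of the $J\delta$-neighbourhood of $\cP\subset G$ lies in a ball of radius $2mJ\delta$. Use normal coordinates there, dilated by $1/\delta$, and put $\psi=(4\psi_0-1)_+$. It vanishes within a definite distance of $\cP$, is at least $1$ at distance $\ge1/2$, and is at most $4C_m(2J)^p$ at distance $\le2J$.

Thus the same function serves for all nearby configurations. By compactness, finitely many functions suffice for a given $J$, and they involve finitely many pieces on compact sets. The strict inequality for these pieces persists for metrics $C^1$-close to the Euclidean one, hence for $\delta\le\delta_0$. By \eqref{wang}, each piece is a subsolution where $|\HH|\le c_n|A|$. Elsewhere it satisfies iii. Both properties pass to maxima.
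\end{proof}

For a point $X=(x,t)$, a number $\tau>0$ and a set $B\subset G$, define the \emph{weight}
\[
W(X,\tau;B)=\frac1\tau\int_{t-2\tau}^{t-\tau}\int_{\{P\in B\}}\rho_X\,d\mu_{t'}\,dt' .
\]
The Gaussian area of a plane increases with the scale. That of a half-plane is the same quantity times a factor which either increases or stays in $[\frac12,1]$. Hence a static flat varifold satisfies
\begin{equation}\label{half}
W(X,\tau';B)\ge\tfrac12W(X,\tau;B)\qquad\text{for }\tau'\ge\tau .
\end{equation}

\begin{Lemma}[Gauss Map Lemma]\label{GML}
For every $\delta>0$ there is $c>0$ such that, for all points $X$ of $\cM$ and all $\tau>0$,
\begin{equation}\label{impl}
u(X,4\tau)\le c\quad\Longrightarrow\quad W\big(X,\tau;B_\delta(P(X))\big)\ge\tfrac12 .
\end{equation}
\end{Lemma}

\begin{proof}
Given $J$, put $J'=84m\lambda J$ and $C_3=C_1(J')^p+1$. Since $p<1$, we can fix $J\ge8C_3$. We may assume that $\delta':=\delta/4m$ is at most the number $\delta_0$ associated with $J'$.

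Suppose that \eqref{impl} fails for constants $c_i\to0$. As $\cM$ has bounded curvature, the conclusion of \eqref{impl} holds for all $X$ when $\tau$ is small. So for each $i$ we can choose a counterexample whose $\tau$ is less than twice the infimum. After rescaling, it is $X_i=(0,0)$ with $\tau=1$, and
\begin{equation}\label{minimal}
\text{\eqref{impl} holds on $\cM_i$, with $c=c_i$, whenever $\tau\le1/2$.}
\end{equation}
The weak limit is static on $(-4,0)$, hence flat by Lemma \ref{flat}. Let $\cP$ be its set of directions, and let $u$ be the potential of $\{t>-4\}$.

\begin{claim}
Let $Y_i$ be points of $\cM_i$ in a compact subset of $\R^N\times[-3,0]$, with $u(Y_i)\le Jc_i$. Then $\limsup\dist(P(Y_i),\cP)\le20\lambda J\delta$.
\end{claim}

\noindent\emph{Proof of the claim.} Write $W_i(s,r)=W(Y_i,s;B_r(P(Y_i)))$. Choose $s_0=s_0(i)$ so small that $W_i(s_0,\delta)\ge\frac12$. With $k=\lceil8\lambda J\rceil$, choose $s_0\le s_1\le\dots\le s_k=\frac14$ such that
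\[
u(Y_i,s_{j+1})-u(Y_i,s_j)\le c_i/8\lambda .
\]
We may assume that each ratio $s_{j+1}/s_j$ either is bounded or tends to infinity. We move up through these scales by steps of two kinds.

\emph{Short steps.} Suppose that $\liminf W_i(\sigma,r)\ge\frac12$, that $\sigma\le\sigma'\le\frac14$, and that $\sigma'/\sigma$ is bounded. Rescale about $Y_i$ so that $\sigma=1$. Since $u(Y_i,1)\to0$, the weak limit is static and flat on the time interval involved. By \eqref{half}, $\liminf W_i(\sigma',r+\delta)\ge\frac14$.

\emph{Long steps.} Suppose that $\liminf W_i(s_j,r)\ge\frac14$ and $s_{j+1}/s_j\to\infty$. Put $\sigma=s_{j+1}/5$, and consider the measure which defines the weight at $(Y_i,s_j)$. By Lemma \ref{potential}(b), the points $Z$ with $u(Z,4\sigma)>c_i$ have measure at most $\frac18$. The points at distance more than $C\sqrt{s_j}$ from $Y_i$ have measure at most $\frac1{16}$.

Thus there is a point $Z_i$ in neither set with $P(Z_i)\in B_r(P(Y_i))$. By \eqref{minimal}, $W(Z_i,\sigma;B_\delta(P(Z_i)))\ge\frac12$. Since $s_j/\sigma\to0$, replacing $Z_i$ by $Y_i$ changes this weight by $o(1)$. Hence $\liminf W_i(\sigma,r+\delta)\ge\frac12$.

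Consecutive bounded ratios are crossed in a single short step, so the two kinds of step alternate. We arrive at $\liminf W_i(\frac14,(2k+2)\delta)\ge\frac14$. At scale $\frac14$ the weight concentrates on $\cP$. Since $2k+2\le20\lambda J$, the claim follows.

\medskip
Now consider
\[
w=\frac{u}{Jc_i}+\frac{|y|^2+2n(t+4)}{8nJ}.
\]
It satisfies $\Box w\ge|\HH|^2/(Jc_i)$ and $w(X_i)\le2/J$. Let $\psi$ be the barrier for $\cP$, $J'$ and $\delta'$, and note that $J'\delta'=21\lambda J\delta$. By the claim, for large $i$ the function $\psi(P)$ is defined on $\{w\le1\}\cap\{-3\le t\le0\}$.

As $c_i\to0$, the function $f=(\psi(P)-C_3w)_+$ is a subsolution there. It vanishes near $\{w=1\}$, so we extend it by zero. Its integral over the times $[-3,-\frac52]$ tends to zero, by varifold convergence. Then \eqref{huisken} shows that $f\to0$ uniformly for $-2\le t\le0$.

Put $\vartheta=1/(2C_3)$. For large $i$ we conclude that $\psi(P)<1$, and therefore $\dist(P,\cP)<\delta'$, on $\{w\le\vartheta\}\cap\{-2\le t\le 0\}$. By the choice of $J$ we have $w(X_i)\le\vartheta/2$.

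Let $B$ be the component of the $\delta'$-neighbourhood of $\cP$ which contains $P(X_i)$. Then $B\subset B_\delta(P(X_i))$, and $1_B(P)$ is locally constant on $\{w\le\vartheta\}$. So $1_B(P)(1-w/\vartheta)_+$ is a subsolution which is at least $\frac12$ at $X_i$. By \eqref{huisken}, $W(X_i,1;B)\ge\frac12$. This contradicts the choice of $X_i$.
\end{proof}

We shall use the lemma in the following form.

\begin{Corollary}\label{slope}
Suppose that $\cM_i$ converges weakly on $I$ to a static varifold $V$, whose directions lie in a finite set $\cP$. Let $K\subset\R^N\times I$ be compact, and let $u_i$ be the potential of a compact neighbourhood of $K$ in $\R^N\times I$. Then $V$ is a sum of planes. Moreover, there are $c_0,C>0$ and $\eta_i\to0$ such that, at every point of $\cM_i$ in $K$ where $u_i\le c_0$:
\begin{enumerate}[(a)]
\item $\dist(P,\cP)\le Cu_i+\eta_i$;
\item the point is within $\eta_i$ of a plane of $V$ whose direction is the element of $\cP$ nearest to $P$.
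\end{enumerate}
\end{Corollary}

\begin{proof}
Fix $\delta$ such that the balls of radius $3\delta$ about the points of $\cP$ are disjoint, with convex distance functions. Let $c$ be given by Lemma \ref{GML}. Fix a slightly larger compact set $K'$ and a small $\tau>0$.

If $X\in K'$ and $u_i(X)\le c/2$, then $u(X,4\tau)\le c$ for large $i$. By Lemma \ref{GML}, $\dist(P(X),\cP)<2\delta$, and $X$ is within $C\sqrt\tau$ of a plane or half-plane of $V$ with the corresponding direction. Since $\tau$ is arbitrary, this gives (b).

For $(x,t_0)\in K$ and $t_0-2\tau\le t\le t_0$, put
\[
w=\frac{2u_i}{c}+\frac{|y-x|^2+2n(t-t_0+2\tau)}{r^2},
\]
with $r$ so small that $\{w\le1\}\subset K'$. The function $(\dist(P,\cP)-3\delta w)_+$ on $\{w<1\}$, extended by zero, is a subsolution. Its integral over the times $[t_0-2\tau,t_0-\tau]$ tends to zero. By \eqref{huisken}, $\dist(P,\cP)\le3\delta w+o(1)$ at $(x,t_0)$ if $w<1$ there. Letting $\tau\to0$ after $i\to\infty$ gives (a), with $c_0=c/4$.

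Finally, suppose that $V$ is a sum of half-planes. Let the two half-planes with direction $P_0$ have multiplicities $a\ge b\ge0$. Take $x$ on the first one, at distance $\varrho$ from the edge, and take $K$ containing $(x,t_0)$. Apply \eqref{huisken}, with pole $(x,t_0)$, to the subsolution $1_{B_{2\delta}(P_0)}(P)(1-w)_+$. Compare its time averages at scales $\tau'\ll\varrho^2$ and $\tau\gg\varrho^2$, where $\tau\ll r^2$. Since $u_i\to0$ in $L^1$, in the limit we get $a\le(a+b)/2$. So $a=b$, and $V$ is a sum of planes.
\end{proof}

\section{The Regularity Lemma}\label{reg}

The aim of this section is the following result.

\begin{Lemma}[Regularity Lemma]\label{RL}
If $\cM_i$ converges weakly to a static varifold on $I$, then $|A|\to0$ uniformly on compact subsets of $\R^N\times I$.
\end{Lemma}

Let $\cP$ be the set of directions of the limit. Fix a smooth function $\psi:G\to[0,\frac1{4n}]$ which equals $\dist(\cdot,\cP)^2$ near $\cP$. The next lemma expresses the fact that a small region of high curvature cannot go on absorbing area from the surrounding sheets, since those cover their planes a fixed number of times.

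\begin{Lemma}\label{local}
Let $\cM_i$ be any sequence which converges weakly, on an interval containing $[-4,4]$, to a static varifold $V$ with directions in $\cP$. Let $\chi=\chi_i\ge0$ be supported in $Q_1$, with $\|\chi\|_{C^2}\le1$, and put $\mathcal E=\mathcal E_i=\iint_{Q_2}|\HH|^2$. Then
\[
\iint\chi|\HH|^2\le4n\iint\psi(P)\,\Box^*\chi+o(\mathcal E).
\]
\end{Lemma}

\begin{proof}
Let $u$ be the potential of $Q_2$. Fix a small $\gamma>0$. Constants $C$ will not depend on $\gamma$, while the terms $o(\mathcal E)$ may. By Corollary \ref{slope}, for large $i$,
\begin{equation}\label{small}
\dist(P,\cP)\le C\gamma\quad\text{on }\{u\le2\gamma\}\cap Q_{7/4}.
\end{equation}

\emph{Step 1. Cutoff functions.} By Lemma \ref{potential}(c), the set $\mathcal Z=\{u\ge\gamma/4\}\cap Q_{7/4}$ has measure at most $C(\mathcal E/\gamma)^q$. Hence
\begin{equation}\label{Z}
\iint_{\mathcal Z}(1+|\HH|)=o(\mathcal E).
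\end{equation}
Take a concave increasing function $\Phi$ with $0\le \Phi(s)\le\min(s,C\gamma)$, and with $\Phi'\ge\frac12$ and $-\Phi''\ge\frac1{4\gamma}$ on $[0,2\gamma]$. Both terms of $\Box\Phi(u)=\Phi'\Box u-\Phi''|\nabla u|^2$ are nonnegative. Testing with a fixed cutoff gives
\[
\iint_{Q_{5/3}\cap\{u\le2\gamma\}}\Big(\Box u+\frac{|\nabla u|^2}{\gamma}\Big)\le C\iint_{Q_2}\Phi(u)(1+|\HH|^2)\le C\mathcal E .
\]
Let $h=h_0(u/\gamma)$, where $h_0$ is a fixed smooth function, constant on $[0,\frac14]$ and zero on $[2,\infty)$. Then
\begin{equation}\label{cut}
\iint_{Q_{5/3}}\big(|\nabla h|^2+|\Box h|\big)\le C\mathcal E/\gamma,\qquad\iint_{Q_{5/3}}|\nabla h|=o(\mathcal E).
\end{equation}
By \eqref{wang} and \eqref{small},
\[
\Box(\psi h^2)\le-\tfrac12h^2|A|^2+C\gamma^2\big(|\nabla h|^2+|\Box h|\big).
\]
So every smooth $\eta$ with $0\le\eta\le1$, supported in $Q_{5/3}$, satisfies
\begin{equation}\label{convex}
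\iint\eta h^2|A|^2\le2\iint\psi h^2\,\Box^*\eta+C\gamma\mathcal E .
\end{equation}

Put $g=\varphi(u/\gamma)^2$, where $0\le\varphi\le1$, $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. Apply \eqref{convex} with $\eta=1$ on $Q_{3/2}$, and with $h_0=0$ on $[0,\frac14]$ and $h_0=1$ on $[\frac12,1]$. By \eqref{Z}, the integral of $|A|^2$ over $Q_{3/2}\cap\spt\nabla g$ is at most $C\gamma\mathcal E+o(\mathcal E)$. Together with \eqref{cut}, this gives
\begin{equation}\label{cross}
\iint_{Q_{3/2}}|A||\nabla g|\le C\mathcal E+o(\mathcal E).
\end{equation}

\emph{Step 2. Comparison with the planes.} Write $V=\sum_jq_j\Pi_j$ with distinct planes $\Pi_j$. By Corollary \ref{slope}(b), in $Q_{7/4}$ we can write $g=\sum_jg_j$ with disjoint supports. On $\spt g_j$ the flow is within $o(1)$ of $\Pi_j$, and $P$ is within $C\gamma$ of its direction.

Let $\pi_j$ be the orthogonal projection to $\Pi_j$ and put $\chi_j(y,t)=\chi(\pi_jy,t)$. Then $\chi-\chi_j=o(1)$ on $\spt g_j$. By \eqref{Z} and \eqref{cut},
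\[
\iint(1-g)\,\partial_t\chi=o(\mathcal E)
\]
and
\[
\iint g_j\,\partial_t(\chi-\chi_j)=\iint\Big(\nabla(\chi-\chi_j)\cdot\nabla g_j-(\chi-\chi_j)(\Box g_j-g_j|\HH|^2)\Big)=o(\mathcal E).
\]
Therefore
\begin{equation}\label{sum}
\iint\chi|\HH|^2=\iint\partial_t\chi=\sum_j\iint g_j\,\partial_t\chi_j+o(\mathcal E).
\end{equation}

On $\spt g_j$, let $\mathcal J$ be the Jacobian of $\pi_j$, and let $\mathbf Z$ be the tangent vector with $d\pi_j\mathbf Z=d\pi_j\HH$. By \eqref{small},
\[
0\le1-\mathcal J\le C\gamma^2,\qquad|\nabla\mathcal J|+|\mathbf Z|\le C\gamma|A| .
\]
Since $\mathcal J\,d\mu$ is the pull-back of the volume form of $\Pi_j$, we have $\partial_t(\mathcal J\,d\mu)=\dv(\mathcal J\mathbf Z)\,d\mu$. Also $\partial_t\chi_j=\dot\chi_j+\mathbf Z\cdot\nabla\chi_j$, where the dot is the time derivative at a fixed point of $\R^N$.

Write $1=\mathcal J+(1-\mathcal J)$ and integrate the second part by parts in time. The terms containing $\mathbf Z\cdot\nabla\chi_j$ cancel, and we obtain
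\begin{equation}\label{calib}
\iint g_j\,\partial_t\chi_j=\iint g_j\mathcal J\dot\chi_j+\iint\chi_j\Big(g_j|\HH|^2-(1-\mathcal J)\partial_tg_j-\mathcal J\mathbf Z\cdot\nabla g_j\Big).
\end{equation}
Substitute $\partial_tg_j=\Box g_j+\Delta g_j$ and integrate the Laplacian by parts. By \eqref{cut} and \eqref{cross}, the last two terms contribute at most $C\gamma\mathcal E+o(\mathcal E)$.

The first term on the right of \eqref{calib} equals $\int\!\!\int_{\Pi_j}N_j\dot\chi_j\,dy\,dt$, where $N_j(y,t)$ is the sum of $g_j$ over the points above $y$. We may assume that $\Pi_j$ meets $B_1$, and we work on the disc $D=\Pi_j\cap B_{5/4}$.

The function $N_j$ is an integer outside the projection of $\mathcal Z$. By Lemma \ref{potential}(c), this projection has measure $o(1)$ at each time. As $\mu^i_t\to V$ uniformly in $t$, the mean of $N_j$ is within $C\gamma^2+o(1)<\frac14$ of $q_j$ for $|t|\le1$. The Poincar\'e inequality then gives
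\[
\int_D|N_j-q_j|\le C\int_D|\nabla N_j|\le C\int_{B_{3/2}}|\nabla g|\,d\mu_t .
\]
Since $\int\dot\chi_j\,dt=0$, the term under consideration is $o(\mathcal E)$, by \eqref{cut}.

\emph{Step 3.} Combine \eqref{sum} and \eqref{calib} with $|\HH|^2\le n|A|^2$, and apply \eqref{convex} with $\eta=\chi$ and $h^2=g$. We get
\[
\iint\chi|\HH|^2\le2n\iint\psi g\,\Box^*\chi+C\gamma\mathcal E+o(\mathcal E).
\]
By \eqref{Z} and $\psi\le\frac1{4n}$,
\[
\iint\psi g\,\Box^*\chi\le\iint\psi\,\Box^*\chi+\frac1{4n}\iint\chi|\HH|^2+o(\mathcal E).
\]
We absorb the middle term. As $\gamma$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{RL}]
After a fixed rescaling, we may assume that $[-4,4]\subset I$ and work in $Q_1$. Let $u_i$ be the potential of $\{t>-3\}$. For $Y=(y,t_Y)\in Q_{3/2}$ and $s\le1$, let $\rho_{Y,s}$ be the kernel with pole $(y,t_Y+2s^2)$, and put
\[
b(Y,s)=\int_{-3}^{t_Y+s^2}\int|\HH|^2\rho_{Y,s}\,d\mu_t\,dt .
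\]

\emph{Step 1. For each $\vartheta>0$ there is $\beta_0>0$ such that the following holds for large $i$. If $Z\in Q_{3/2}$, $R\le1$, $b(Z,R)\le\beta_0$ and $r=R/100$, then every $\chi\ge0$ supported in $Q_r(Z)$ satisfies}
\begin{equation}\label{quant}
\iint\chi|\HH|^2\le4n\iint\psi(P)\,\Box^*\chi+\vartheta\|\chi\|\iint_{Q_{2r}(Z)}|\HH|^2 .
\end{equation}
Here $\|\chi\|$ is the $C^2$ norm after rescaling $Q_r(Z)$ to $Q_1$.

If not, rescale a sequence of counterexamples with $b(Z,R)\to0$ so that $r=1$. The weak limit is static on an interval containing $[-4,4]$. By Lemma \ref{potential}(b), $u_i\to0$ in measure on the rescaled flows. Corollary \ref{slope}, applied to the original sequence, shows that the directions of the limit lie in $\cP$. This contradicts Lemma \ref{local}.

\emph{Step 2. If $\vartheta$ is small and $0<\beta\le\beta_0$, then for large $i$}
\begin{equation}\label{ind}
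b(Y,s)\le\beta\quad\text{\emph{for all dyadic $s\le2^{-10}$ and all $Y\in Q_{1+12\sqrt s}$.}}
\end{equation}

Fix a small $T_0>0$, depending on $\beta$. For $s\ge T_0$, \eqref{ind} holds when $i$ is large, because the limit is static. Let $s<T_0$, and assume \eqref{ind} for all larger dyadic scales. Put $\tau=t_Y+2s^2-t$ and
\[
\chi(z,t)=\theta(t)\,\xi\big(|z-y|/\tau^{3/8}\big)\,\rho_{Y,s}(z,t).
\]
Here $\xi=1$ on $[0,1]$ and $\xi=0$ on $[2,\infty)$. The function $\theta$ equals $1$ for $s^2\le\tau\le T_0$, and decays monotonically to zero at $\tau=s^2/2$ and at $\tau=2T_0$.

Cover $\spt\chi$ by cylinders $Q=Q_r(Z)$ with $Z=(z,t)\in\spt\chi$, where $R=100r$ is the least dyadic number $\ge2s+\tau^{3/4}$. Then $4r^2\le\tau/40$, so neighbouring cylinders have comparable sizes. We can arrange that the cylinders $2Q=Q_{2r}(Z)$ have bounded overlap, and choose a subordinate partition of unity with $\|\chi_Q\|\le C$.

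The parabolic distance from $Z$ to $Y$ is at most $3\sqrt R$, and $R\ge2s$. So $Z\in Q_{1+12\sqrt R}$, and by induction $b(Z,R)\le\beta$. Summing \eqref{quant} for the functions $\chi_Q\chi$ gives
\begin{equation}\label{summed}
\iint\chi|\HH|^2\le4n\iint\psi(P)\,\Box^*\chi+\vartheta\sum_Q\|\chi_Q\chi\|\iint_{2Q}|\HH|^2 .
\end{equation}

We claim that the last sum is at most $C\beta$, with $C=C(n,N)$. If $r|z-y|\le\tau$, then $\|\chi_Q\chi\|\le C\inf_{2Q}\rho_{Y,s}$. Also $\rho_{Y,s}\le C\rho_{Y,2s}$ for $\tau\ge s^2/4$. So these cylinders contribute at most $Cb(Y,2s)\le C\beta$.

For the other cylinders we have $|z-y|^2/\tau\ge\tau/r^2$, and
\[
\|\chi_Q\chi\|\le C\tau^{-n/2}e^{-|z-y|^2/8\tau},\qquad\iint_{2Q}|\HH|^2\le Cr^nb(Z,R)\le C\beta r^n .
\]
Those in one dyadic range of $\tau$ therefore contribute at most
\[
C\beta\,(\tau/r^2)^Ce^{-c\tau/r^2}\le C\beta\,r^2/\tau\le C\beta\,(s^2/\tau+\tau^{1/2}).
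\]
This is summable over $s^2/2\le\tau\le2T_0$, which proves the claim.

Next we estimate the first term on the right of \eqref{summed}. We have $\Box^*\rho_{Y,s}\le0$, and $\theta'\le0$ where $\tau\le s^2$. The part of $\theta'$ where $\tau\ge T_0$ contributes $o(1)$ as $i\to\infty$, since $\psi(P)\to0$ in measure. The derivatives of $\xi$ are supported where $|z-y|^2/\tau\ge\tau^{-1/4}$. They contribute at most a quantity $\omega(T_0)$ which tends to zero with $T_0$.

Similarly, $b(Y,s)\le\iint\chi|\HH|^2+\omega(T_0)+o(1)$. All these errors are uniform in $Y$ and $s$. Hence
\[
b(Y,s)\le C\vartheta\beta+2\omega(T_0)+o(1).
\]
Choose $\vartheta$ with $C\vartheta\le\frac12$, then $T_0$ small, and then $i$ large. This closes the induction.

\emph{Step 3.} Letting $s\to0$ in \eqref{ind}, we get $u_i\le\beta$ on $Q_1$. As $\beta$ is arbitrary, Corollary \ref{slope} gives $\dist(P,\cP)\to0$ uniformly on $Q_1$. If the curvature were unbounded near an interior point, point selection would give a nonflat limit with constant Gauss map, which is absurd. So the convergence to the planes is smooth, and $|A|\to0$.
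\end{proof}

\section{The proof of the main theorems}\label{proofs}

We continue with the flow $\cM$. Let us start with two consequences of the Regularity Lemma.

\begin{Lemma}\label{conseq}
\begin{enumerate}[(a)]
\item Every sequence of blow-downs of $\cM$ subconverges smoothly on $t<0$ to a sum of planes through the origin. In particular, for each $K$, $\sqrt{-t}\,|A|\to0$ uniformly on $\{|x|\le K\sqrt{-t}\}$ as $t\to-\infty$.
\item Given $\epsilon,R_0>0$ there are $R,c>0$ with the following property. If a rescaling of $\cM$ is defined on $Q_R$ and $\iint_{Q_R}|\HH-\ee^\perp|^2\le c$ for a unit vector $\ee$, then $|A|\le\epsilon/4$ on $Q_{R_0}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A weak limit of blow-downs is a self-shrinker \cite{Hu,I2}. So (a) follows from Lemma \ref{flat}, Corollary \ref{slope} and Lemma \ref{RL}.

If (b) failed, we would get an eternal weak limit along which $\HH-\ee^\perp\to0$ in $L^2_{loc}$. It satisfies $\HH=\ee^\perp$ and
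\[
\frac d{dt}\int\phi\,d\mu_t=\int\big(D\phi\cdot\ee^\perp-\phi|\ee^\perp|^2\big)d\mu_t=\int D\phi\cdot\ee\,d\mu_t .
\]
Thus it is the flow of a translator. By Lemma \ref{flat} it is static, and Lemma \ref{RL} gives a contradiction.
\end{proof}

We now inflate a flat region until it touches the set of high curvature. Let $\ee$ be a fixed unit vector, and write $z=\langle y,\ee\rangle$.

\begin{Lemma}\label{front}
For small $\epsilon>0$ there are rescalings $\cM_i$, defined on $Q_{R_i}$ with $R_i\to\infty$, such that:
\begin{enumerate}[i.]
\item $|A|\ge\epsilon$ at a point of $\cM_i$ lying over $(0,0)$;
\item in $\{z>t\}$ they converge smoothly to a flow with $|A|\le\epsilon e^{-(z-t)/2}$;
\item along each trajectory of this limit which stays bounded as $t\to-\infty$, we have $\ee^\perp\to0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $T$ be large. For $t<-T$ put
\[
\tau=-T-t,\qquad s=\frac{|x|^2}{4\tau},\qquad\kappa=\sqrt{\frac{1+s}\tau},\qquad\Psi=\frac{f(s)}{\sqrt\tau},
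\]
where $f(s)=K+e^{s/2}$. Since $\Box s=(s-n/2)/\tau$ and $|\nabla s|^2\le s/\tau$, for a large $K=K(n)$ we have
\[
\Box\Psi\ge\tau^{-3/2}\Big(\frac K2+e^{s/2}\,\frac{2-n+s}4\Big)\ge c\,\kappa^2\Psi .
\]
Consider the quotient $\min(|A|,\epsilon\kappa)/\Psi$ on $\cM$. It tends to zero as $s\to\infty$. For bounded $s$ it tends to zero as $\tau\to0$ and, by Lemma \ref{conseq}(a), as $\tau\to\infty$. It is not identically zero, because $\cM$ is not flat. So it attains a positive maximum $S_T$ at a point with coordinates $x_T$, $\tau_T$ and $s_T$. By Lemma \ref{conseq}(a), $S_T\to0$ as $T\to\infty$.

We have $\Box|A|\le C|A|^3$ where $A\ne0$. If $C\epsilon^2<c$, the maximum cannot occur where $|A|<\epsilon\kappa$. Hence $|A|\ge\epsilon\kappa$ there, and
\[
S_T=\epsilon\sqrt{1+s_T}/f(s_T).
\]
It follows that $s_T\to\infty$. Moreover $|x_T|^2/T\to\infty$. Indeed, if this ratio were bounded, then $\tau_T=o(T)$, and the bound $|A|\ge\epsilon/\sqrt{\tau_T}$ would contradict Lemma \ref{conseq}(a).

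Where $s<s_T$ we have $\epsilon\kappa/\Psi>S_T$, and therefore
\begin{equation}\label{touch}
|A|\le S_T\Psi=\epsilon\sqrt{\frac{1+s_T}{\tau}}\;\frac{f(s)}{f(s_T)} .
\end{equation}
Rescale about the maximum point by the factor $|x_T|/2\tau_T$, rotating $-x_T/|x_T|$ to $\ee$. In the new coordinates $(y,t)$ the flow exists for $t<s_T$, and
\[
\tau=s_T-t,\qquad s-s_T=\frac{|y-2t\ee|^2}{4\tau}-(z-t).
\]
Letting $T\to\infty$, we obtain i and ii.

To prove iii, fix $R$. For $|y|\le R$ and $-s_T^2-1\le t\le-C_R$, the last formula gives $s-s_T\le-\frac12\min(|t|,s_T)+3R$. By \eqref{touch} and interior estimates, on a slightly smaller region,
\[
|\HH|+|\partial_tP|\le C_R\,e^{-\min(|t|,s_T)/4}.
\]
So, between the times $-s_T^2$ and $t$, the position and the tangent plane along a trajectory change by at most $Ce^{-|t|/4}+o(1)$.

In the original coordinates, the point of the trajectory at time $-s_T^2$ has position $x_T+o(|x_T|)$ and time $-(\frac14+o(1))|x_T|^2$. By Lemma \ref{conseq}(a), its tangent plane contains the radial direction in the limit. Hence $|\ee^\perp|\le Ce^{-|t|/4}$ along the trajectory of the limit flow.
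\end{proof}

Fix this sequence and a weak limit of it, with $\epsilon$ so small that $|A|\le\epsilon$ implies $|\HH|\le\frac14$. Divide $\R^N\times\R$ into closed unit cubes. We may assume that $\sup|A|$ over each cube has a limit in $[0,\infty]$ as $i\to\infty$. We call the cube \emph{bad} if this limit exceeds $\epsilon/2$. The cubes containing the origin are bad, and all bad cubes lie in $\{z-t\le C\}$. Define their \emph{shadow}
\[
\cS=\big\{(y,t):\ |y-y'|\le\tfrac12(t-t')\text{ for some $(y',t')$ in a bad cube}\big\}.
\]
It is a closed subset of $\{z-t\le C\}$, and the convergence is smooth outside it.

\begin{Lemma}\label{sheets}
Outside $\cS$, the limit flow is a disjoint union of relatively open sheets $\Sigma_1,\dots,\Sigma_k$, with $k\ge1$, which have the following properties.
\begin{enumerate}[(a)]
\item $\int_{\Sigma_\alpha}\rho_X\,d\mu_t\to1$ as $t\to-\infty$, for every $X$.
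\item There are vectors $p_\alpha\perp\ee$ such that, for large $L$, the sheet $\Sigma_\alpha$ contains a point $X_\alpha=(2L\ee+p_\alpha+O(e^{-L/2}),L)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Outside $\cS$, trajectories have speed at most $\frac14$. Followed backwards they never enter $\cS$, and $z-t$ increases at a rate of at least $\frac34$. By Lemma \ref{front} and interior estimates, they converge exponentially as $t\to-\infty$, and so do the immersions. The limit immersion is proper and totally geodesic. By the entropy bound, it consists of finitely many planes $\Pi_1,\dots,\Pi_k$, some of which may coincide in $\R^N$. Let $\Sigma_\alpha$ be the union of the trajectories which come from $\Pi_\alpha$.

For $t\ll0$ the ball $B_{|t|/2}$ misses $\cS$, and each $\Sigma_\alpha$ is exponentially close to $\Pi_\alpha$ there. This gives (a). Since $\Theta((0,0),\tau)\ge1$ for all $\tau$, it also gives $k\ge1$.

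By Lemma \ref{front}(iii), each $\Pi_\alpha$ is parallel to $\ee$. Choose $p_\alpha\in\Pi_\alpha$ orthogonal to $\ee$. The trajectory which comes from $2L\ee+p_\alpha$ stays in $\{z-t\ge L-1\}$ up to time $L$, and moves by $O(e^{-L/2})$. This gives (b).
\end{proof}

Now we compare the monotonicity formulas of the different sheets.

\begin{proof}[Proof of Theorem \ref{ancient}]
Let $g$ be a smooth function on $\R^N\times\R$, with values in $[0,1]$ and bounded derivatives, which vanishes near $\cS$ and equals $1$ outside the $2$-neighbourhood of $\cS$. Let $\mathcal T\subset\{z-t\le C\}$ be the support of its derivatives. Put
\[
\chi_\alpha=g\,1_{\Sigma_\alpha}+\frac{1-g}k .
\]
By smooth convergence, these functions are also defined on any compact part of $\cM_i$ for large $i$. We have $\sum_\alpha\chi_\alpha=1$, and $\Box\chi_\alpha$ is bounded and supported in $\mathcal T$.

Let $\rho_\alpha$ and $v_\alpha$ correspond to the pole $X_\alpha$, and let $\rho_0$ correspond to $(2L\ee,L)$. Apply \eqref{huisken} on $\cM_i$ to $\chi_\alpha$ times a spatial cutoff, between times $t_0<t_1<L$. Let $i\to\infty$, remove the cutoff, and let $t_0\to-\infty$ and $t_1\to L$. By Lemma \ref{sheets}, both boundary terms tend to $1$, so they cancel.

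Sum over $\alpha$ and use $\sum_\alpha\Box\chi_\alpha=0$. For every compact set $K\subset\{t<L\}$ we obtain
\begin{equation}\label{key}
\limsup_{i\to\infty}\sum_\alpha\iint_K\chi_\alpha|\HH-v_\alpha^\perp|^2\rho_\alpha\le C\sum_\alpha\iint_{\mathcal T}|\rho_\alpha-\rho_0| .
\end{equation}
The constants in what follows do not depend on $L$.

With $\tau=L-t$ we have
\[
\frac{\rho_0(y,t)}{\rho_0(0,0)}=\Big(\frac L\tau\Big)^{n/2}\exp\Big(z-t-\frac{|y-2t\ee|^2}{4\tau}\Big).
\]
Let $\Omega=\{|y|+|t|\le L^{2/3}\}$. On $3\Omega$,
\begin{equation}\label{close}
\Big|\frac{\rho_\alpha}{\rho_0}-1\Big|+|v_\alpha-\ee|+|D\log\rho_0-(\ee,-1)|\le CL^{-1/3},
\end{equation}
where $D$ is the space-time gradient. The first bound uses $p_\alpha\perp\ee$.

On $\{z-t\le C\}$, the quantity $d=|y|+|t|$ is bounded by a multiple of $1+|z-t|+|y-2t\ee|$. So the exponent above is at most $C-c\,d^2/(L+d)$. Consequently the integral of $\rho_0$ over $\mathcal T\setminus\Omega$ is at most $Ce^{-cL^{1/3}}\rho_0(0,0)$. The same holds for $\rho_\alpha$, whose pole differs by a bounded vector.

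Let $\Gamma=\sum\rho_0(Z)$, summed over the centres $Z\in2\Omega$ of the bad cubes. Then $\Gamma\ge c\,\rho_0(0,0)$. Each point $Y=(y,t)\in\mathcal T\cap\Omega$ is at bounded distance from the cone $\{|y-y_Z|\le\frac12(t-t_Z)\}$ of some bad centre $Z=(y_Z,t_Z)$.

If $Z\in2\Omega$, then \eqref{close} gives $\rho_0(Y)\le C\rho_0(Z)e^{-(t-t_Z)/4}$. If $Z\notin2\Omega$, then $t-t_Z\ge cL^{2/3}$. In this case $z-t\le C-cL^{2/3}$ at $Y$, and the contribution is exponentially small. Using the area bounds, we find $\iint_{\mathcal T\cap\Omega}\rho_0\le C\Gamma$. By \eqref{close}, the right side of \eqref{key} is at most $CL^{-1/3}\Gamma$.

On the other hand, Lemma \ref{conseq}(b) gives $\iint_{Q_R(Z)}|\HH-\ee^\perp|^2\ge c$ for each bad centre $Z$ and all large $i$. The cylinders $Q_R(Z)$ have bounded overlap. By \eqref{close} and $\sum_\alpha\chi_\alpha=1$, the left side of \eqref{key} with $K=3\Omega$ is at least $(c-CL^{-2/3})\Gamma$.

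For large $L$ these two bounds are incompatible. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Point selection near $(x_0,T)$ gives a nonflat, complete, ancient blow-up limit with bounded curvature. Its entropy is at most that of the initial submanifold. By Theorem \ref{ancient} it has a limit of one of the types (a)--(d), and this is again a blow-up limit at $(x_0,T)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Type (d) requires $n\ge3$, which gives i. In case ii every blow-up limit satisfies $|A|\le C|\HH|$, so the minimal ones are flat.

In case iii every blow-up limit has a bounded Lagrangian angle $\theta$ (compare \cite{Ne}). On a self-shrinker it satisfies $\Delta\theta=\frac12x\cdot\nabla\theta$. Integration by parts against the Gaussian shows that $\theta$ is constant. The shrinker is then a smooth complete minimal cone, that is, a plane.
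\end{proof}

\end{document}
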